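\documentclass[10pt]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\def\CC{\mathcal C}
\def\BB{\mathbb B}
\def\DD{\mathscr D}
\def\PP{\mathscr P}
\def\HH{\mathscr H}
\def\Sz{\mathfrak S}
\def\d{\mathrm d}
\def\e{\mathrm e}
\def\dv{\operatorname{div}}
\def\dist{\operatorname{dist}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\QED{\hfill$\blacksquare$\par\vskip 8pt}
\def\Proof{\noindent{\bf Proof.} }

\begin{document}
\begin{center}
{\Large\bf Szeg\H o--Widom asymptotics for orthogonality\\[3pt] on Riemann surfaces of any genus}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
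\end{center}

\begin{abstract}
Orthogonal sections are the analogues of orthogonal polynomials on a compact Riemann surface. Bertola found their strong asymptotics for an analytic weight on one oval of a real elliptic curve. We obtain strong asymptotics in every genus, on every compact set of finite length with finitely many non-degenerate components, and for every positive measure satisfying Szeg\H o's condition. That condition is also necessary. Without any assumption on the length, the norms still have the order predicted by Szeg\H o's integral, and the Widom factors of the Chebyshev problem are bounded. In particular, the Widom factors of all planar continua are bounded by an absolute constant.
\end{abstract}

\tableofcontents

\section{Introduction}
A polynomial is a meromorphic function on the sphere with a single pole, so it is natural to orthogonalize functions with prescribed poles on a compact Riemann surface. Bertola introduced such \emph{orthogonal sections} in connection with Pad\'e approximation \cite{B1}. A related orthogonality occurs in periodic random tilings \cite{BGK}.

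Their behaviour for large degree was determined in \cite{B2} by a Riemann--Hilbert analysis. There the surface is a real elliptic curve, and the measure has a positive analytic density on a whole oval. Higher genus and supports made of arcs are among the problems left open in that paper. The closest later work known to us is by Lahiry \cite{La}. He treats the supremum norm in any genus, for finite unions of discs with analytic boundary; this does not include ovals or arcs.

On the sphere the reference result is Widom's theorem for systems of $C^{2+}$ arcs and curves \cite{Wi}. Measures with a singular part on one $C^{1+}$ Jordan region or arc are treated in \cite{BEZ,Bu}, and homogeneous subsets of the real line in \cite{PY}. For rough sets even the order of magnitude of the extremal norms has been in question. The Chebyshev norms divided by the $n$-th power of the capacity (the \emph{Widom factors}) are bounded for quasidiscs \cite{AN}, and are $O(\log n)$ for finite unions of continua \cite{An}. Their boundedness for such unions is recorded as an open problem in \cite{La}.

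The purpose of this paper is to remove the restrictions on the genus, on the weight and on the smoothness of the support. The overall plan is Widom's: solve an extremal problem in a Hardy space, and turn its solution into a trial function by a Faber projection. Faber projections on a surface are also used in \cite{La}, and kernels with poles of higher order are classical in the theory of generalized Faber polynomials \cite{Su}. The new ingredient is Lemma \ref{key}. It damps the Faber kernel by a weight built from the kernel itself, and this costs only a constant factor in the leading coefficient.

\subsection{Description of setup and results}
Let $\CC$ be a compact Riemann surface of genus $g\ge0$, with a point $\infty$ and a local coordinate $z$ vanishing there. Throughout, $E\subset\CC\setminus\{\infty\}$ is a compact set with \emph{finitely many components, none of which is a point}. Let $\DD\ge0$ be a divisor, possibly zero, disjoint from $E\cup\{\infty\}$. Put
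\[
\PP_n=\{f \text{ meromorphic on }\CC:\ \dv f\ge-n\infty-\DD\}.
\]
We call $f$ \emph{monic} if $f=z^{-n}(1+O(z))$. Monic elements of $\PP_n$ exist for $n\ge 2g$. Let $\mu$ be a finite positive measure on $E$ with infinite support. The orthogonal section $\pi_n$ is the monic element of $\PP_n$ orthogonal to $\PP_{n-1}$ in $L^2(\mu)$. Equivalently, it is the monic element of least norm.

Let $\Omega$ be the component of $\CC\setminus E$ containing $\infty$. Let $G$ be its Green function with pole at $\infty$, extended by zero; it is continuous away from $\infty$. Define the capacity $\kappa$ by $G=-\log|\kappa z|+o(1)$, and let $\omega$ be the harmonic measure at $\infty$. Write
\[
\d\mu=\mu'\,\d\omega+\d\mu_s,\qquad \Sz(\mu)=\exp\int\log\mu'\,\d\omega ,
\]
with $\mu_s$ singular with respect to $\omega$. \emph{Szeg\H o's condition} is $\Sz(\mu)>0$.

\paragraph{Results.} The first theorem needs no further hypothesis.

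\begin{theorem}\label{thmA}
There are constants $0<c_1\le c_2<\infty$, independent of $\mu$, such that
\[
c_1\Sz(\mu)\le\liminf_{n\to\infty}\frac{\|\pi_n\|_\mu^2}{\kappa^{2n}}\le\limsup_{n\to\infty}\frac{\|\pi_n\|_\mu^2}{\kappa^{2n}}\le c_2\Sz(\mu).
\]
Moreover, for all large $n$ there is a monic $P\in\PP_n$ with $\max_E|P|^2\le c_2\kappa^{2n}$.
\end{theorem}

To state the strong asymptotics we separate the sides of $E$. By our hypothesis on $E$, the surface $\Omega$ has finitely generated homology and no punctures. It is therefore the interior of a compact bordered Riemann surface $\widehat\Omega$, whose border we call $\BB$. Near $\BB$ we use the coordinate $s=t+i\theta$, where $t=G$ and $\theta$ is a conjugate of $G$. Thus $\BB$ is a finite union of circles of total length $2\pi$ in $\theta$. Let $\psi(s)\in\CC$ be the point with coordinate $s$. Fix a holomorphic differential $\d x$ without zeros on $\CC\setminus\{\infty\}$ \cite[\S26]{Fo}, and put $\psi'=\d x/\d s$.

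\begin{assumption}\label{ass}
At almost every point of $\BB$, the function $\psi'$ has a finite non-zero non-tangential limit.
\end{assumption}

This holds whenever $\partial\Omega$ has finite length (Lemma \ref{length}), so corners, cusps, crossings and arbitrary rectifiable arcs are allowed. Let $\BB_0$ be the set where the limit exists, and denote by $\psi(\theta)$, $\psi'(\theta)$ the boundary values there. We shall see that $\psi$ is at most two-to-one on $\BB_0$. For a function $\varphi$ on $\BB$ define its sum over the sides, and define a weight $W$, by
\begin{equation}\label{sharp}
\varphi^\sharp(q)=\sum_{\theta\in\BB_0,\ \psi(\theta)=q}\varphi(\theta),\qquad
\int_\BB\varphi\,W\,\d\theta=\int\varphi^\sharp\,\mu'\,\d\omega .
\end{equation}
By convention $\varphi^\sharp=0$ on a fixed $\omega$-null Borel set carrying $\mu_s$.

Let $\HH_n$ consist of the meromorphic functions $f$ on $\Omega$ with $\dv f\ge-n\infty-\DD$ there, which are of Smirnov class near $\BB$ and satisfy $\|f\|_W^2=\int_\BB|f|^2W\d\theta<\infty$. (Smirnov class means that $\log^+|f(t+i\,\cdot)|$ is uniformly integrable as $t\to0$.) The \emph{model function} $f_n$ is the monic element of $\HH_n$ of least norm.

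\begin{theorem}\label{thmB}
Suppose that Assumption \ref{ass} holds and $\Sz(\mu)>0$. Then $\kappa^{-n}\|f_n\|_W$ is bounded above and away from zero, and as $n\to\infty$:
\begin{enumerate}
\item $\|\pi_n\|_\mu^2=\|f_n\|_W^2\,(1+o(1))$;
\item $\|\pi_n-f_n^\sharp\|_\mu=o(\kappa^n)$;
\item $\kappa^{-n}\e^{-nG}|\pi_n-f_n|\to0$ locally uniformly in $\Omega\setminus\DD$;
\item if $\CC\setminus\Omega$ has zero area, the normalized counting measures of the zeros of $\pi_n$ tend weakly to $\omega$.
\end{enumerate}
\end{theorem}

Neither hypothesis can be omitted. If $\Sz(\mu)=0$, then $\kappa^{-n}\|\pi_n\|_\mu\to0$ by Theorem \ref{thmA}. Appendix \ref{julia} exhibits a Jordan curve for which item 1 fails with $\mu=\omega$. For analytic data, the exponential accuracy found in \cite{B2} persists in every genus.

\begin{theorem}\label{thmC}
Let $E=\partial\Omega$ be a finite union of disjoint analytic Jordan curves, let $\DD$ lie in $\Omega$, and let $\mu$ have a positive analytic density. Then, for some $c>0$,
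\[
\|\pi_n\|_\mu^2=\|f_n\|_W^2\big(1+O(\e^{-cn})\big),\qquad \max_E|\pi_n-f_n^\sharp|=O(\kappa^n\e^{-cn}).
\]
The convergence in item 3 is exponentially fast on each compact set.
\end{theorem}

\subsubsection{Real curves and the elliptic case}
Suppose that $\CC$ has an antiholomorphic involution $\star$ preserving $\infty$ and $\DD$, with $z(p^\star)=\overline{z(p)}$. Let $E$ be any finite union of real ovals and arcs of ovals. By uniqueness $\pi_n$ is real on $E$, so our orthogonality is the bilinear one of \cite{B1,B2}. The involution exchanges the two sides of $E$, and $f_n^\sharp=2\Re f_{n,+}$, where $f_{n,+}$ is the boundary value from either side. Theorem \ref{thmB} thus covers arcs and higher genus for fixed measures, as asked in \cite[Section 4]{B2}.

In the setting of \cite{B2} we have $\CC=\mathbb C/(\mathbb Z+\tau\mathbb Z)$ with $\tau\in i\mathbb R_+$, $z=p$, $E=\{\Im p=|\tau|/2\}$ and $\DD=(a)$ with $0<a<1$. Take $\d\mu=\e^{w}\d p+\d\mu_s$, where now $w$ and $\e^w$ need only be integrable. Then $\Omega$ is the strip $|\Im p|<|\tau|/2$ modulo $1$. With theta functions normalized so that $\theta_1(p+1)=-\theta_1(p)$, we have
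\[
\e^G=|\Phi|,\qquad \Phi(p)=\frac{\theta_4(p;2\tau)}{\theta_1(p;2\tau)},\qquad \kappa=\frac{\theta_1'(0;2\tau)}{\theta_4(0;2\tau)}.
\]
Let $S$ be the periodic holomorphic function, real on $\mathbb R$, for which $2\Re S$ is the Poisson integral of the boundary values $-w$ on both edges. Every $f\in\HH_n$ has the form $\e^{S(p)}\Phi(p)^n\Phi(p-a)h(p)$, where $h(p+1)=(-1)^{n+1}h(p)$, and $\|f\|_W$ is the $L^2$ norm of $h$ on the two edges. Expanding $h$ in a Fourier series gives
\begin{gather*}
f_n(p)=\kappa^n\e^{S(p)-S(0)}\Phi(p)^n\,\frac{\Phi(p-a)K_n(p)}{\Phi(-a)K_n(0)},\qquad
\|f_n\|_W^2=\frac{\kappa^{2n}\e^{-2S(0)}}{\Phi(a)^2K_n(0)},\\
K_n(p)=\sum_{m\in\mathbb Z+\frac{n+1}2}\frac{\e^{2\pi imp}}{2\cosh(2\pi m|\tau|)} .
\end{gather*}
The function $K_n$ is proportional to $\theta_2/\theta_4$ for even $n$ and to $\theta_3/\theta_4$ for odd $n$. This is the leading term of \cite{B2}, which therefore holds throughout the Szeg\H o class.

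\paragraph{Notations.}
Distances $|p-q|$, balls $B(q,r)$, area and length $\mathcal H^1$ refer to the flat metric $|\d x|$. The level curve $\Gamma_t=\{G=t\}$ is oriented by increasing $\theta$. We write $f(s)$ for $f(\psi(s))$. The letters $c,C$ denote positive constants independent of $n$, $t$ and the points involved.

\section{The order of magnitude of the norms}
Fix $t_0>0$ so that $s$ is a coordinate on $\{0<G<2t_0\}$ and this set avoids $\DD$. Fix $r_0>0$ so that the closed balls of radius $r_0$ centred in $\{G\le t_0\}$ are Euclidean discs in $x$, and every component of $E$ has diameter greater than $2r_0$. For small $t>0$ we abbreviate
\[
p=\psi(t+i\theta),\qquad \delta=t\,|\psi'(t+i\theta)|,\qquad \Delta_\theta=\{s:\ |s-t-i\theta|<t/4\}.
\]
The mean value inequality gives $\delta^2\le C\operatorname{area}\psi(\Delta_\theta)$. The area of $\{0<G<2t\}$ tends to zero, so $\sup_\theta\delta\to0$. Hence $\psi$ maps the disc $|s-t-i\theta|<t/2$ univalently into $B(p,r_0)$. Koebe's theorems, and Harnack's inequality for $G$, now give
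\begin{equation}\label{koebe}
\delta/8\le\dist(p,E)\le2\delta,\qquad \psi(\Delta_\theta)\subset B(p,C\delta).
\end{equation}
By Fubini's theorem and the injectivity of $\psi$, for Borel sets $A\subset\BB$,
\begin{equation}\label{area}
\int_A\delta^2\,\frac{\d\theta}t\le C\operatorname{area}\bigcup_{\theta\in A}\psi(\Delta_\theta).
\end{equation}

\subsection{The kernel estimate}
\begin{lemma}\label{beur}
For $q\in E$ and $0<\rho\le r\le r_0/2$ we have $\ \omega(B(q,2r))\ge c\,(r/\rho)^{1/2}\max_{|q'-q|\le\rho}G(q')$.
\end{lemma}
\Proof Let $M(r)$ and $N(r)$ be the maximum and the mean of the subharmonic function $G\ge0$ on $\partial B(q,r)$. The function $G$ vanishes on a continuum joining $q$ to this circle. Beurling's projection theorem \cite[Section III.9]{GM} therefore gives
\[
M(\rho)\le C_0(\rho/r)^{1/2}M(r).
\]
The Poisson integral gives $M(r)\le3N(2r)$. Choose $\eta\in(0,1)$ with $6C_0\eta^{1/2}\le1$. Then $N(\eta r)\le M(\eta r)\le N(2r)/2$. Since $2\pi\omega$ is the Laplacian of $G$, Jensen's formula yields
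\[
M(r)\le6\big(N(2r)-N(\eta r)\big)=6\int_{\eta r}^{2r}\omega(B(q,y))\frac{\d y}y\le6\log(2/\eta)\,\omega(B(q,2r)).
\]
The two displayed inequalities prove the claim.\QED

Let $\lambda\ge\omega$ be a finite measure on $E$. Define
\[
k_t(\theta,q)=\Big(\frac{\delta}{|p-q|}\Big)^4,\qquad V_t(\theta)=1+\frac1t\int_Ek_t(\theta,q)\,\d\lambda(q).
\]
\begin{lemma}\label{key}
For small $t$,
\begin{equation}\label{schur}
\sup_{q\in E}\int_\BB k_t(\theta,q)\,V_t(\theta)^{-1/2}\,\frac{\d\theta}t\le C,\qquad
\int_\BB V_t^{1/2}\,\d\theta\le2\pi+C\lambda(E).
\end{equation}
Moreover, for each fixed $r>0$,
\begin{equation}\label{far}
\sup_{q\in E}\int_{|p-q|\ge r}k_t(\theta,q)\,\frac{\d\theta}t\to0\qquad(t\to0).
\end{equation}
\end{lemma}
\Proof By \eqref{area} the integral in \eqref{far} is at most $Cr^{-4}\sup\delta^2$, which tends to zero. For the first inequality in \eqref{schur} it thus suffices to consider $|p-q|\le r_0/2$.

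Let $\rho=\dist(q,\Gamma_t)$. For $j\ge0$ with $r=2^j\rho\le r_0/2$, put $A_j=\{\theta:\ r\le|p-q|<2r\}$. The closed ball of radius $\rho$ about $q$ contains a point where $G=t$. So Lemma \ref{beur} gives $\omega(B(q,2r))\ge c\,2^{j/2}t$. For $\theta\in A_j$ the ball $B(q,2r)$ lies within distance $4r$ of $p$. Hence
\[
V_t(\theta)\ge c\,2^{j/2}(\delta/r)^4,\qquad\text{and so}\qquad k_t(\theta,q)V_t(\theta)^{-1/2}\le C\,2^{-j/4}(\delta/r)^2 .
\]
By \eqref{koebe}, the sets $\psi(\Delta_\theta)$ with $\theta\in A_j$ lie in $B(q,Cr)$. Thus \eqref{area} gives $\int_{A_j}(\delta/r)^2\d\theta/t\le C$. Summing over $j$ proves the first inequality.

For the second, write $V_t^{1/2}=V_t^{-1/2}V_t$, insert the definition of $V_t$ in the last factor, and integrate the first inequality against $\lambda$.\QED

\subsection{Cauchy kernels and multipliers}
We use the following classical fact \cite{Fay,B1}. Let $\mathscr A$ be a divisor of degree one less than the genus, such that no non-zero function has divisor $\ge-\mathscr A$. Then there is a meromorphic kernel $\mathbf C(p,q)$, a differential in $p$ and a function in $q$, with
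\[
\dv_p\mathbf C\ge\mathscr A-q,\qquad \dv_q\mathbf C\ge-\mathscr A-p,\qquad \operatorname*{res}_{p=q}\mathbf C=1 .
\]
On $\CC$ we take $\mathscr A=2g\infty-a_1-\dots-a_{g+1}$, with generic points $a_j\in\{G>2t_0\}$, and write $\mathbf C=\mathbf c(p,q)\,\d x(p)$. Near the diagonal, $\mathbf c-1/(x(p)-x(q))$ is holomorphic. On the Schottky double of $\widehat\Omega$ we take such a kernel $\widehat{\mathbf C}$ with its divisor near the mirror image of $\infty$.

\paragraph{Splitting.} Let $\xi$ be holomorphic in $\{t<G<t_0\}$, where $0\le t<t_0/4$. Integrating $\xi$ against $\widehat{\mathbf C}$ over $\Gamma_*=\Gamma_{t_0/2}$ gives a linear decomposition $\xi=\xi^+-\xi^-$. Here $\xi^+$ is holomorphic in $\{G>t\}$, including $\infty$, and $\xi^-$ is holomorphic in $\{0<G<t_0\}$ and across $\BB$. Moreover
\begin{equation}\label{split}
|\xi^+(\infty)|+\sup_{0<G\le t_0/4}|\xi^-|\le C\max_{\Gamma_*}|\xi| .
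\end{equation}

\paragraph{Outer multipliers.} Let $b\le0$ belong to $L^1(\BB)$. Let $h_b$ be the holomorphic function on the half-cylinders $\Re s>0$ which is real at $\Re s=\infty$ and whose real part is the Poisson integral of $b$. Split $\xi(s)=h_b(s-t)$ and put $O_{t,b}=\exp\xi^+$. This function is holomorphic in $\{G>t\}$. By \eqref{split} and the maximum principle,
\begin{equation}\label{outer}
|O_{t,b}|\le\e^{C\|b\|_1},\qquad |O_{t,b}(\infty)|\ge\e^{-C\|b\|_1},\qquad |O_{t,b}(t+i\theta)|\le\e^{b(\theta)+C\|b\|_1}\ \text{ a.e.}
\end{equation}
Note that $O_{0,0}=1$. Kolmogorov's weak-type bound for conjugate functions and \eqref{split} show that, if $t_j\to0$ and $b_j\to b$ in $L^1$, then
\begin{equation}\label{cont}
O_{t_j,b_j}(t_j+i\,\cdot)\to O_{0,b}(i\,\cdot)\ \text{ in measure},\qquad O_{t_j,b_j}(\infty)\to O_{0,b}(\infty).
\end{equation}

\paragraph{Monodromy.} By the Behnke--Stein theorem \cite[\S28]{Fo}, there are holomorphic differentials $\eta_j$ on a neighbourhood of $\widehat\Omega$ in the double whose periods are dual to a basis of $H_1(\Omega,\mathbb Z)$. A multivalued meromorphic function with single-valued modulus becomes single-valued on multiplication by a suitable member of the compact family
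\begin{equation}\label{u}
u=\exp\Big(i\sum_j\alpha_j\int_\infty\eta_j\Big),\qquad 0\le\alpha_j\le2\pi .
\end{equation}
Let $|\Phi|=\e^G$ with $\Phi\sim1/(\kappa z)$, and choose $u_n$ in \eqref{u} so that $\Psi_n=u_n\Phi^n$ is single-valued. Then $\kappa^n\Psi_n$ is monic. Locally in the collar and across $\BB$ we have $\Psi_n=v_n\e^{ns}$, where $v_n$ and $1/v_n$ are holomorphic and bounded uniformly in $n$.

\subsection{Faber sections}
From now on $t=1/n$. Let $\partial_x$ denote $\d/\d x$ in the variable $p$. For bounded $\varphi$ on $\BB$ and $q\in E$ define
\[
T_n\varphi(q)=-\frac1{2\pi i}\int_{\Gamma_t}\varphi(\theta)\,\Psi_n(p)\,(t\psi')^3\,\partial_x^3\mathbf c(p,q)\,\d x(p).
\]
Since $|\Psi_n|\le C$ on $\Gamma_t$ and $|\partial_x^3\mathbf c|\le C|p-q|^{-4}$, we have
\begin{equation}\label{Tbound}
|T_n\varphi(q)|\le C\int_\BB|\varphi(\theta)|\,k_t(\theta,q)\,\frac{\d\theta}t .
\end{equation}

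\begin{lemma}\label{faber}
Let $n$ be large. Let $F$ be meromorphic in $\{G>t\}$ with $\dv F\ge-\DD$, and suppose $|F|\le M$ in $\{t<G<t_0\}$. Put $\varphi(\theta)=F(t+i\theta)$. Then there is $P\in\PP_n$ whose coefficient of $z^{-n}$ is $\kappa^{-n}(F(\infty)+O(M/n))$, and such that
\[
P=T_n\varphi+O(Mn^{-1/4})\quad\text{uniformly on }E .
\]
\end{lemma}
\Proof In $\{t<G<t_0\}$ put $U=F\Psi_n(t\psi')^3$, and define $\xi$ by $\partial_x^3U=(F+\xi)\Psi_n$. We have $\partial_x=(1/\psi')\partial_s$. The term in which all three derivatives fall on $\e^{ns}$ is $F\Psi_n$. So Cauchy's estimates give $\xi=O(M/n)$ on the fixed curve $\Gamma_*$. The function
\[
f=(F+\xi^+)\Psi_n=\partial_x^3U+\xi^-\Psi_n
\]
is meromorphic in $\{G>t\}$, and $\dv f\ge-n\infty-\DD$. For $t<t'<t_0$ set
\begin{equation}\label{proj}
P(q)=\frac1{2\pi i}\int_{\Gamma_{t'}}f(p)\,\mathbf C(p,q)+\begin{cases}0,&G(q)<t',\\ f(q),&G(q)>t'.\end{cases}
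\end{equation}
By Cauchy's theorem this defines a meromorphic function on $\CC$, independent of $t'$. The only pole of the integral is at $\infty$, and has order at most $2g<n$. Thus $P\in\PP_n$, and $P$ has the same leading coefficient as $f$. By \eqref{split} it is as stated.

For $q\in E$, integrate the term $\partial_x^3U$ by parts three times and let $t'\downarrow t$. This gives $T_n\varphi(q)$. The term $\xi^-\Psi_n$ contributes at most
\[
\frac{CM}n\int\frac{|\psi'|\,\d\theta}{|p-q|}=CM\int k_t^{1/4}\d\theta\le CM\Big(\int k_tV_t^{-1/2}\d\theta\Big)^{1/4}\Big(\int V_t^{1/6}\d\theta\Big)^{3/4}\le CMt^{1/4},
\]
by H\"older's inequality and \eqref{schur} with $\lambda=\omega$.\QED

\subsection{Proof of Theorem \ref{thmA}}
Take $\lambda=\omega$ and $b_t=-\frac12\log V_t$. By \eqref{schur}, $\|b_t\|_1\le C$. Let $h$ be positive and continuous on $\CC$. Solve the Dirichlet problem in $\Omega$ with data $\log h$, complete the solution to a multivalued holomorphic function, exponentiate, and multiply by a factor \eqref{u}. This gives a bounded holomorphic function $F_h$ on $\Omega$ with
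\[
|F_h(\infty)|=\exp\int\log h\,\d\omega,\qquad |F_h|\le Ch\ \text{ on $\Gamma_t$ for small }t .
\]
Here and in the rest of this proof $c,C$ are independent of $h$ and $\mu$.

Apply Lemma \ref{faber} to $F=F_hO_{t,b_t}$. By \eqref{outer}, $|\varphi|\le Ch(p)V_t^{-1/2}$. So \eqref{Tbound}, \eqref{schur}, \eqref{far} and the uniform continuity of $h$ give $|P|\le Ch+o(1)$ uniformly on $E$. For large $n$ the leading coefficient of $P$ has modulus at least $c\kappa^{-n}\exp\int\log h\,\d\omega$. The choice $h=1$ proves the last assertion of the theorem. In general we obtain
\begin{equation}\label{hbound}
\limsup\kappa^{-2n}\|\pi_n\|_\mu^2\le C\int h^2\d\mu\ \exp\Big(-\int\log h^2\,\d\omega\Big).
\end{equation}
By Lusin's theorem, \eqref{hbound} extends to Borel functions $h$ bounded above and away from zero. Take $h^2=\varepsilon$ on an $\omega$-null carrier of $\mu_s$, and $h^2=\varepsilon+1/(\mu'+\varepsilon)$ elsewhere. The right side is then at most $C(1+\varepsilon\mu(E))\exp\int\log(\mu'+\varepsilon)\d\omega$. This tends to $C\Sz(\mu)$ as $\varepsilon\to0$.

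For the lower bound, let $a$ run over the points of $\DD$ in $\Omega$, with multiplicity, and let $G_a$ be the Green function with pole $a$. The function $\log|\pi_n|-nG-\sum G_a$ is subharmonic in $\Omega$. Hence $\int\log|\pi_n|\,\d\omega\ge n\log\kappa-\sum G(a)$. Jensen's inequality gives $\|\pi_n\|_\mu^2\ge\e^{-2\sum G(a)}\Sz(\mu)\kappa^{2n}$.\QED

\begin{remark}\rm
Let $E$ be a continuum of capacity one in the plane, so that its diameter lies between $2$ and $4$. With $r_0=1/2$, the estimates \eqref{koebe}, \eqref{area} and \eqref{schur} hold for all $t\le1$ with absolute constants. Let $F$ be outer in the exterior of $\Gamma_{1/n}$, with boundary modulus $V_{1/n}^{-1/2}$. Then $|F(\infty)|\ge c$ by \eqref{schur} and Jensen's inequality. The function
\[
P(q)=\frac{3!}{2\pi i}\int_{\Gamma_{1/n}}F\,\Phi^n\Big(\frac{\Phi}{n\Phi'}\Big)^3\frac{\d x}{(x-q)^4}
\]
is a polynomial of degree $n$ with leading coefficient $F(\infty)(n+1)(n+2)(n+3)/n^3$. By \eqref{schur}, $|P|\le C$ on $E$. So \emph{the Widom factors of all planar continua, in all degrees, are bounded by one absolute constant.}
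\end{remark}

\section{Asymptotic analysis}
\subsection{The boundary correspondence}
\begin{lemma}\label{length}
If $\mathcal H^1(\partial\Omega)<\infty$, then Assumption \ref{ass} holds.
\end{lemma}
\Proof Take $\lambda=\omega+\mathcal H^1|_{\partial\Omega}$. Let $q\in E$ be nearest to $p$, at distance $d$. Each circle about $q$ of radius less than $d$ meets both $\Omega$ and $E$, hence meets $\partial\Omega$. So $\lambda(B(q,d))\ge d$, and \eqref{koebe} gives $V_t(\theta)\ge c\delta/t=c|\psi'(t+i\theta)|$. By \eqref{schur}, $\psi'$ belongs to the Hardy class $H^{1/2}$ on each annulus of the collar. A non-zero function of this class has finite non-zero non-tangential limits almost everywhere \cite{Du}.\QED

For the rest of this section, Assumption \ref{ass} holds and $\Sz(\mu)>0$. Call a Borel set $Y\subset\BB_0$ \emph{good} if it lies in a proper arc of $\BB$ and has the following two properties:
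\begin{itemize}
\item[-] $\psi$ is bi-Lipschitz on $Y$, and the derivative of $x\circ\psi$ along $Y$ is $i\psi'$;
\item[-] $|\psi'(t+i\theta)|$ is bounded above and away from zero, uniformly for $\theta\in Y$ and small $t$.
\end{itemize}

\begin{lemma}\label{good}
The set $\BB_0$ is a countable disjoint union of good sets. If $\theta_1\ne\theta_2$ in $\BB_0$ have the same image, then $\psi'(\theta_1)/\psi'(\theta_2)$ is a negative real number. In particular $\psi$ is at most two-to-one on $\BB_0$.
\end{lemma}
\Proof For a Gaussian rational $a\ne0$ and $m\in\mathbb N$, consider the set of $\theta\in\BB_0$ such that
\[
|\psi'(s)-a|\le|a|/2\quad\text{whenever}\quad|\Im s-\theta|\le\Re s\le1/m .
\]
These sets cover $\BB_0$. Make them disjoint and cut them into pieces lying in short arcs. For $\theta,\theta'$ in one piece, integrate $\psi'$ along the sides of the two cones up to their meeting point. This gives
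\[
|x(\psi(\theta))-x(\psi(\theta'))-ia(\theta-\theta')|\le2^{-1/2}|a||\theta-\theta'|,
\]
so $\psi$ is bi-Lipschitz on the piece. To find the derivative at $\theta$, replace $i\theta'$ by $\varepsilon|\theta-\theta'|+i\theta'$. This moves the image by $O(\varepsilon|\theta-\theta'|)$, and the new point approaches $i\theta$ non-tangentially as $\theta'\to\theta$. Letting $\theta'\to\theta$ and then $\varepsilon\to0$ shows that the derivative is $i\psi'(\theta)$.

Suppose that $\psi(\theta_1)=\psi(\theta_2)$ and the ratio is not negative. Then $\beta_1\psi'(\theta_1)=\beta_2\psi'(\theta_2)$ for some $\beta_j$ with $\Re\beta_j>0$. The points $\psi(i\theta_j+\varepsilon\beta_j)$ are at distance $o(\varepsilon)$ from each other. By Koebe's theorem, balls of radius $c\varepsilon$ about them are covered by the images of two disjoint discs. This contradicts the injectivity of $\psi$. Finally, three numbers cannot have pairwise negative ratios.\QED

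The harmonic measure $\omega$ is the image of $\d\theta/2\pi$ under $\psi$. By the area formula on good sets, it is carried by $\Sigma=\psi(\BB_0)$ and has density $\frac1{2\pi}\sum_{\psi(\theta)=q}|\psi'(\theta)|^{-1}$ with respect to $\mathcal H^1|_\Sigma$. Delete from $\BB_0$ the preimage of the chosen carrier of $\mu_s$, which is a null set. Then $\mu|_\Sigma=\mu'\omega=w\,\mathcal H^1|_\Sigma$ for some density $w$, and \eqref{sharp} holds with $W=(w\circ\psi)|\psi'|$. It follows that
\[
2\pi W\ge\mu'\circ\psi,\qquad \int W\d\theta\le2\mu(E),
\]
so $\log W\in L^1$. For $\varphi\in L^2(W)$ and $Q\in L^2(\mu)$ we have
\begin{equation}\label{adj}
\|\varphi^\sharp\|_\mu\le\sqrt2\,\|\varphi\|_W,\qquad \langle Q,\varphi^\sharp\rangle_\mu=\langle Q\circ\psi,\varphi\rangle_W .
\end{equation}

\begin{lemma}\label{RL}
For $\varphi_1,\varphi_2\in L^2(W)$ we have $\ \langle(\varphi_1\Psi_n)^\sharp,(\varphi_2\Psi_n)^\sharp\rangle_\mu-\langle\varphi_1\Psi_n,\varphi_2\Psi_n\rangle_W\to0$.
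\end{lemma}
\Proof By \eqref{adj} and density, we may suppose that $\varphi_j$ is supported in one set $Y_j$ of the partition in Lemma \ref{good}. If $Y_1=Y_2$, the difference is zero. Otherwise it equals
\[
\int_Y\varphi_1(\theta)\,\overline{\varphi_2(\sigma(\theta))}\;v_n(i\theta)\,\overline{v_n(i\sigma(\theta))}\;\e^{in(\theta-\sigma(\theta))}\,W\d\theta ,
\]
where $Y=Y_1\cap\psi^{-1}(\psi(Y_2))$ and $\sigma=(\psi|_{Y_2})^{-1}\circ\psi$. The map $\sigma$ is Lipschitz, and $\sigma'<0$ almost everywhere by Lemma \ref{good}. Hence $\theta\mapsto\theta-\sigma(\theta)$ sends absolutely continuous measures on $Y$ to absolutely continuous measures. The amplitudes form a precompact subset of $L^1(Y)$, so the Riemann--Lebesgue lemma applies.\QED

\begin{lemma}\label{blow}
If $\varphi$ is bounded and vanishes outside a compact good set $Y$, then $\|T_n\varphi-(\varphi\Psi_n)^\sharp\|_\mu\to0$.
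\end{lemma}
\Proof Given $q\in E$, let $\psi(\theta_0)$ be a point of $\psi(Y)$ nearest to $q$. For $\theta\in Y$ we have $|p-q|\ge ct$ by \eqref{koebe}, and also
\[
|p-q|\ge\tfrac12|\psi(\theta)-\psi(\theta_0)|-Ct\ge c|\theta-\theta_0|-Ct .
\]
Thus $k_t(\theta,q)\le C(1+|\theta-\theta_0|/t)^{-4}$ on $Y$, and $T_n\varphi$ is uniformly bounded on $E$. If $q\notin\psi(Y)$, then $T_n\varphi(q)\to0$ by \eqref{far}.

Now let $q=\psi(\theta_0)$, where $\theta_0$ is a Lebesgue point of $\varphi$. Put $\theta=\theta_0+ty$. Locally uniformly in $y$,
\[
\psi'(t+i\theta)\to\psi'(\theta_0),\qquad \frac{x(p)-x(q)}t\to\psi'(\theta_0)(1+iy),\qquad \frac{\Psi_n(t+i\theta)}{\Psi_n(i\theta_0)}\to\e^{1+iy}.
\]
The bound on $k_t$ controls the tails, and so
\[
\frac{T_n\varphi(q)}{\Psi_n(i\theta_0)}\to\varphi(\theta_0)\,\frac{3!}{2\pi}\int_{\mathbb R}\frac{\e^{1+iy}}{(1+iy)^4}\,\d y=\varphi(\theta_0).
\]
The remaining points of $\psi(Y)$ form a subset of $\Sigma$ of zero length, which is $\mu$-null. The bounded convergence theorem finishes the proof.\QED

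\subsection{Model problem}
Write $\HH=\HH_0$, so that $\HH_n=\Psi_n\HH$. Since $\log W\in L^1$, there is a zero-free outer function on $\Omega$ whose boundary modulus is comparable to $W^{1/2}$; here \eqref{u} removes the monodromy. Multiplication by it identifies $\HH$ with the ordinary Hardy space $H^2$ of $\widehat\Omega$, with poles allowed at $\DD$. Hence $\HH$ is a Hilbert space, and point evaluations are locally uniformly bounded on $\Omega\setminus\DD$.

The elements of $\HH$ that are bounded near $\BB$ are dense. Indeed, for $F\in\HH$ take $FO_{0,b}$ with $b=-\log^+(|F|/A)$, let $A\to\infty$, and use \eqref{outer} and \eqref{cont}.

We have $f_n=\kappa^nF_n\Psi_n$, where $F_n\in\HH$ minimizes $\|\,|u_n|F\|_W$ subject to $F(\infty)=1$. Since $|u_n|^{\pm1}\le C$, the numbers $\nu_n=\kappa^{-2n}\|f_n\|_W^2$ are bounded above and away from zero. Minimality means that
\begin{equation}\label{repro}
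\langle f,f_n\rangle_W=\|f_n\|_W^2\cdot(z^nf)(\infty),\qquad f\in\HH_n .
\end{equation}

To prove items 1--3 of Theorem \ref{thmB}, it suffices to prove them along any subsequence on which the parameters $\alpha_j$ of $u_n$ converge. Fix such a subsequence. Then $|u_n|\to|u|$ uniformly. Put $\|F\|_*=\|\,|u|F\|_W$, let $F_*$ be the minimizer for this norm, and let $\nu=\|F_*\|_*^2$. The ratio of the two norms tends to one uniformly. Hence
\begin{equation}\label{Fn}
\nu_n\to\nu,\qquad \|F_n-F_*\|_*^2=\|F_n\|_*^2-\nu\to0 .
\end{equation}

\subsection{Trial sections}
\begin{proposition}\label{upper}
Along the subsequence, $\limsup\kappa^{-2n}\|\pi_n\|_\mu^2\le\nu$.
\end{proposition}
\Proof Take $\lambda=\omega+\mu$. Apply the Cauchy--Schwarz inequality in \eqref{Tbound}, use \eqref{schur}, and integrate against $\mu$. For bounded $\varphi$ this gives
\begin{equation}\label{twoweight}
\|T_n\varphi\|_\mu^2\le C\int_E\int_\BB|\varphi|^2V_t^{1/2}k_t\,\frac{\d\theta}t\,\d\mu\le C\int_\BB|\varphi|^2V_t^{3/2}\,\d\theta .
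\end{equation}

{\bf (1.) A limiting majorant for $V_t$.} Let $\Theta(q)=\limsup_{r\to0}\lambda(B(q,r))/r$. The density theorem \cite[Theorem 6.9]{Ma} says that $\lambda(X)\ge cy\,\mathcal H^1(X)$ for any Borel set $X$ on which $\Theta\ge y$. Summing over dyadic level sets gives $\int_\Sigma\Theta\,\d\mathcal H^1\le C\lambda(E)$. Therefore $|\psi'|\,\Theta\circ\psi\in L^1(\BB)$.

Let $\theta\in\BB_0$ and $q=\psi(\theta)$. As $t\to0$ we have $\delta\sim t|\psi'(\theta)|\sim|p-q|$. By \eqref{koebe}, $k_t(\theta,q')\le C(1+|q-q'|/\delta)^{-4}$ for all $q'\in E$ and small $t$. Integrating against $\lambda$, we find a constant $C_1$ such that
\[
\limsup_{t\to0}V_t\le V_0:=1+C_1|\psi'|\,\Theta\circ\psi\quad\text{a.e.},\qquad V_0\in L^1(\BB).
\]

{\bf (2.) The construction.} Fix $A\ge1$, and fix $F\in\HH$ bounded near $\BB$ with $F(\infty)\neq0$. Put
\[
b_t=-\log^+\big(\max(V_t,V_0)/A\big),\qquad b=-\log^+(V_0/A).
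\]
Then $b_t\to b$ almost everywhere. By \eqref{schur} the $b_t$ are bounded in $L^2$, so $b_t\to b$ in $L^1$. Let $P_n$ be the section that Lemma \ref{faber} associates with $FO_{t,b_t}$. Let $\varphi_n$ be the boundary values of $FO_{t,b_t}$ on $\Gamma_t$, and let $\varphi=FO_{0,b}$. By \eqref{outer} and \eqref{cont},
\[
\varphi_n\to\varphi\ \text{ in measure},\qquad |\varphi_n|\le C\min(1,A/V_t).
\]
The leading coefficient of $P_n$ is $\kappa^{-n}(\varphi(\infty)+o(1))$.

{\bf (3.) The norm of $P_n$.} Let $Z$ be a finite disjoint union of compact good sets on which the $V_{1/n}$ are uniformly bounded for large $n$. By step (1.), the measure $|\BB\setminus Z|$ can be made as small as we wish. Let $\chi$ be the indicator function of $Z$. We have $|\varphi_n|^2V_t^{3/2}\le CA^{3/2}$ everywhere. So \eqref{twoweight}, with bounded convergence on $Z$, gives
\[
\limsup\|T_n(\varphi_n-\chi\varphi)\|_\mu^2\le CA^{3/2}|\BB\setminus Z| .
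\]
Lemma \ref{blow} gives $\|T_n(\chi\varphi)-(\chi\varphi\Psi_n)^\sharp\|_\mu\to0$. By \eqref{adj}, $\|((1-\chi)\varphi\Psi_n)^\sharp\|_\mu^2\le C\int_{\BB\setminus Z}W\d\theta$. Letting $|\BB\setminus Z|\to0$ and using Lemma \ref{faber}, we conclude that
\[
\|P_n-(\varphi\Psi_n)^\sharp\|_\mu\to0 .
\]
By Lemma \ref{RL}, $\|P_n\|_\mu\to\|\varphi\|_*$. Hence
\[
\limsup\kappa^{-2n}\|\pi_n\|_\mu^2\le\frac{\|FO_{0,b}\|_*^2}{|(FO_{0,b})(\infty)|^2}.
\]
Let $A\to\infty$. Then $b\to0$ in $L^1$, and the right side tends to $\|F\|_*^2/|F(\infty)|^2$ by \eqref{outer} and \eqref{cont}. Finally let $F\to F_*$ in $\HH$.\QED

\subsection{Epilogue: asymptotics and zero density}
\noindent{\bf Proof of Theorem \ref{thmB}.} The restriction of $\pi_n$ to $\Omega$ is a monic element of $\HH_n$. By \eqref{adj} and \eqref{repro}, $\langle\pi_n,f_n^\sharp\rangle_\mu=\|f_n\|_W^2$. By \eqref{Fn} and Lemma \ref{RL}, $\|f_n^\sharp\|_\mu^2=\|f_n\|_W^2+o(\kappa^{2n})$. Therefore
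\[
0\le\kappa^{-2n}\|\pi_n-f_n^\sharp\|_\mu^2=\kappa^{-2n}\|\pi_n\|_\mu^2-\nu+o(1).
\]
Together with Proposition \ref{upper}, this proves items 1 and 2.

The functions $H_n=(\pi_n-f_n)/(\kappa^n\Psi_n)$ are bounded in $\HH$, because $\|\pi_n\|_W\le\sqrt2\|\pi_n\|_\mu$. For $\varphi\in L^2(W)$, formulas \eqref{adj}, \eqref{Fn} and Lemma \ref{RL} give
\[
\langle H_n,|u_n|^2\varphi\rangle_W=\kappa^{-n}\langle\pi_n-f_n^\sharp,(\varphi\Psi_n)^\sharp\rangle_\mu+o(1)\to0 .
\]
Thus $H_n\to0$ weakly in $\HH$, and hence locally uniformly in $\Omega\setminus\DD$. This is item 3.

The functions $\pi_n/(\kappa^n\Psi_n)$ are bounded in $\HH$ and equal $1$ at $\infty$. So they have a bounded number of zeros in each compact subset of $\Omega$, and $n^{-1}\log|\pi_n|\to G+\log\kappa$ in $L^1_{\rm loc}(\Omega\setminus\{\infty\})$. Suppose that $\CC\setminus\Omega$ has zero area. In $\{G<t_0\}$ the functions $n^{-1}\log|\pi_n|$ are then subharmonic, and uniformly bounded above by the maximum principle. They are therefore precompact in $L^1_{\rm loc}$, and every limit equals $G+\log\kappa$ almost everywhere. Taking Laplacians gives item 4.\QED

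\subsubsection{Analytic data}
\noindent{\bf Proof of Theorem \ref{thmC}.} By reflection, $\psi$ continues univalently to a thin annulus about each circle of $\BB$, and the image meets $E$ only for $\Re s=0$. The weights $W_n=|u_n|^2W$ continue holomorphically to a fixed neighbourhood of $\BB$, with $W_n^{\pm1}$ uniformly bounded.

We first continue $F_n$. Write $\widehat{\mathbf C}=\widehat{\mathbf c}(p,q)\,\d s(p)$ near $\BB$, and consider the Cauchy integral
\[
I_n(p)=\int_\BB\widehat{\mathbf c}(p,i\theta)\,\overline{F_n}\,W_n\,\d\theta .
\]
For $p$ on the mirror side, $\widehat{\mathbf c}(p,\cdot)\in\HH$. So \eqref{repro} gives $I_n(p)=\nu_n\widehat{\mathbf c}(p,\infty)$ there, and this function is analytic across $\BB$. On the other side, $I_n$ belongs to $H^2$ of the collar, with bounded norm. The jump of $I_n$ is $2\pi\overline{F_n}W_n$. Hence $\overline{F_n}$ is the boundary value of an $H^2$ function of bounded norm on a fixed collar. By reflection, the $F_n$ are holomorphic and uniformly bounded in $|\Re s|\le\varepsilon$, for some $\varepsilon>0$.

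Define the monic section $P_n$ by \eqref{proj} with $f=f_n$. For $q\in E$, move the contour to $\Re s=-\varepsilon$. Each preimage of $q$ in $\BB$ contributes a residue, and so
\[
P_n=f_n^\sharp+O(\kappa^n\e^{-\varepsilon n})\quad\text{uniformly on }E .
\]
Put $Q=P_n-\pi_n\in\PP_{n-1}$. Then $\langle Q,f_n^\sharp\rangle_\mu=0$ by \eqref{adj} and \eqref{repro}. Thus
\[
\|Q\|_\mu^2=\langle Q,P_n\rangle_\mu\le C\kappa^n\e^{-\varepsilon n}\|Q\|_\mu .
\]
In the same way $\|\pi_n\|_\mu^2=\langle\pi_n,P_n\rangle_\mu=\|f_n\|_W^2+O(\kappa^{2n}\e^{-\varepsilon n})$.

Since $W$ is bounded below, $Q/(\kappa^n\Psi_n)$ has $H^2$ norm $O(\e^{-\varepsilon n})$. It is therefore $O(\e^{-\varepsilon n})$ on compact subsets of $\Omega\setminus\DD$, and $O(\sqrt n\,\e^{-\varepsilon n})$ on $\Gamma_{1/n}$. The maximum principle gives $Q=O(\sqrt n\,\kappa^n\e^{-\varepsilon n})$ on $E$. Finally, fix a small $t'>0$. Formula \eqref{proj} shows that $(P_n-f_n)/(\kappa^n\Psi_n)=O(\e^{-nt'})$ on $\Gamma_{2t'}$, and hence in $\{G\ge2t'\}$.\QED

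\section{Conclusion and open problems}
For fixed positive measures on a set of finite length with finitely many non-degenerate components, Szeg\H o's condition is necessary and sufficient for the asymptotics of Theorem \ref{thmB}, in every genus. The order of magnitude of the norms requires no regularity of the set at all. The following questions are not settled here.
\begin{itemize}
\item[-] Assumption \ref{ass} cannot simply be dropped, but we do not claim that it is necessary. It would be interesting to characterize the sets on which Theorem \ref{thmB} holds.
\item[-] We have not treated mass points in $\Omega$, or sets with infinitely many components. On the real line both are allowed in \cite{PY}.
\item[-] Our proofs use the minimizing property of $\pi_n$. They do not apply to the bilinear pairing on a non-real curve. We have also not considered weights varying with $n$. Both problems are raised in \cite{B2}.
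\end{itemize}

\appendix
\section{A Jordan curve on which the norm formula fails}\label{julia}
Let $E\subset\mathbb C$ be the Julia set of $R(\zeta)=\zeta^2+a$ with $0<|a|<1/4$, and take $\mu=\omega$ and $\DD=0$. The set $E$ is a Jordan curve of capacity one, so $\psi$ extends to a homeomorphism of $\BB$ onto $E$. With this extension, \eqref{sharp} gives $W=1/2\pi$. Hence $f_n=\Phi^n$ and $\|f_n\|_W=1$.

We recall from \cite{BGH} that $\pi_{2^k}$ is the iterate $R^{\circ k}$. Indeed, $\omega$ is the balanced invariant measure of $R$, so
\[
\int Q\,\overline{R^{\circ k}}\,\d\omega=\int\overline\zeta\ 2^{-k}\!\!\sum_{R^{\circ k}(y)=\zeta}\!\!Q(y)\ \d\omega(\zeta).
\]
If $\deg Q<2^k$, the sum does not depend on $\zeta$, and $\int\zeta\,\d\omega=0$ by symmetry.

Write $\Phi^{-1}(y)=y+\sum_{j\ge0}\beta_jy^{-j}$. The $\beta_j$ do not all vanish, because $R(\Phi^{-1}(y))=\Phi^{-1}(y^2)$ and $a\ne0$. By invariance,
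\[
\|\pi_{2^k}\|_\omega^2=\int|\zeta|^2\d\omega=1+\sum_j|\beta_j|^2>1\qquad\text{for all }k .
\]
Thus item 1 of Theorem \ref{thmB} fails on this curve.

\end{document}
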